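\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
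\newcommand{\cR}{\mathcal R}

\title{The Baum--Connes Conjecture with Coefficients\\ for $p$-adic Groups and Their Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected semisimple group over a $p$-adic field and let $\Gamma$ be a lattice in $G$. We prove that the assembly map
\[
K_*^{\mathrm{top}}(G;B)\longrightarrow K_*(B\rtimes_rG)
\]
is bijective for all coefficient algebras $B$ if and only if the same holds for $\Gamma$. Thus the Baum--Connes conjecture with coefficients for a single lattice implies it for $G$ and for all of its closed subgroups. The proof uses a $p$-adic symbol calculus on $L^2(G/\Gamma)$ and the spectral gap of this representation. For a definite simply connected group $\mathbf G$ over a number field $F$, we deduce that the conjecture with coefficients holds for $\mathbf G(F)$ exactly when it holds for $\mathbf G(\mathbb A)$.
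\end{abstract}

\tableofcontents

\section{Introduction}\label{sintro}

Many analytic properties of a locally compact group can be read off from a lattice. Amenability, property (T) and the Haagerup property each hold for the group exactly when they hold for the lattice. It is natural to ask the same about the Baum--Connes conjecture \cite{BCH}. For a second countable locally compact group $H$ acting on a separable $C^*$-algebra $B$, this conjecture predicts that the assembly map
\[
\mu_{H,B}\colon K_*^{\mathrm{top}}(H;B)\longrightarrow K_*(B\rtimes_rH)
\]
is bijective. We say that $H$ \emph{satisfies BCC} if this is so for every $B$. Some groups do not satisfy BCC \cite{HLS}, and counterexamples with $B=\C$ have recently been announced \cite{OpenAI}. We refer to \cite{Valette} for a recent account of the subject.

For reductive groups, the case $B=\C$ is well understood. Lafforgue proved it for reductive groups over local fields and for cocompact lattices in $\SL_3$ \cite{Laf02}. Chabert, Echterhoff and Nest extended the first result to all linear algebraic groups over local fields of characteristic zero \cite{CEN}. Cocompact lattices of higher rank are treated in the recent preprint \cite{Decay}.

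Much less is known with arbitrary coefficients. Higson and Kasparov proved BCC for groups with the Haagerup property \cite{HK}, which include the simple $p$-adic groups of rank one. Lafforgue proved it for hyperbolic groups \cite{Laf12}. His method is obstructed in higher rank by strong property (T) \cite{Laf08}, and BCC is open for the simple $p$-adic groups of rank at least two and for their lattices. One implication between these two problems has long been available: BCC passes to closed subgroups, by Oyono-Oyono \cite{Oyono} for discrete groups and by Chabert and Echterhoff \cite{CE} in general.

The opposite implication is of a different nature. For a cocompact lattice $\Gamma\subset G$, BCC for $\Gamma$ amounts to the conjecture for $G$ with coefficients of the form $B\otimes C(G/\Gamma)$. One would like to remove the second factor by integrating over $G/\Gamma$. Integration is not a $*$-homomorphism, however, and it gives no evident map in $K$-theory. We know of no earlier result that carries BCC from a lattice up to a non-compact $p$-adic group with property (T).

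In this paper we prove this implication. For an isotropic almost simple group $G$, let $G^+$ be the subgroup generated by the unipotent elements. It equals $G$ in the simply connected case.

\begin{theorem}\label{tmain}
Let $G$ be the group of rational points of a connected, isotropic, almost simple group over a finite extension of $\Qp$. Let $\Gamma$ be a lattice in $G$ with $G^+\Gamma=G$. Then $\Gamma$ satisfies BCC if and only if $G$ satisfies BCC.
\end{theorem}

The theorem extends at once to products and to adelic groups.

\begin{corollary}\label{csemisimple}
Let $G$ be a finite product of groups of rational points of simply connected semisimple groups over $p$-adic fields, where $p$ may vary. The following are equivalent:
\begin{enumerate}
\item some lattice in $G$ satisfies BCC;
\item $G$ satisfies BCC;
\item every closed subgroup of $G$ satisfies BCC.
\end{enumerate}
\end{corollary}

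\begin{corollary}\label{cadelic}
Let $\mathbf G$ be a simply connected semisimple group over a number field $F$, compact at every archimedean place. The following are equivalent:
\begin{enumerate}
\item $\mathbf G(F)$ satisfies BCC;
\item $\mathbf G(F_v)$ satisfies BCC for every finite place $v$;
\item $\mathbf G(\mathbb A)$ satisfies BCC.
\end{enumerate}
\end{corollary}

In particular, all lattices in a group $G$ as in Corollary \ref{csemisimple} behave alike with respect to BCC, whether or not they are commensurable. These results do not decide BCC in higher rank. They show that the problem for a $p$-adic group is equivalent to the problem for any one of its lattices.

The idea of the proof is to replace integration over $X=G/\Gamma$ by a $K$-theoretic dimension of $L^2(X)$. The failure of BCC is measured by certain obstruction groups. The operators of order zero on $L^2(X)$ form an extension of a commutative algebra of symbols by the compact operators. If the stabilizers on the symbol space satisfy BCC, the symbols contribute nothing to the obstruction groups. The identity operator then behaves like a compact projection and defines an endomorphism $t$ of these groups. Since the identity lies in $C(X)$, the hypothesis on $\Gamma$ gives $t=0$. On the other hand, the decomposition $L^2(X)=\C\oplus L^2_0(X)$ gives $t=1+t_0$. A tensor power of $L^2_0(X)$ is tempered, and we deduce from the conjecture without coefficients that $t_0$ is nilpotent. So the obstruction groups vanish.

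The stabilizers may themselves have property (T), so we argue by induction over a class of subgroups of $G$. Each of them acts on the quotient of $X$ by a compact open subgroup of the centralizer of its semisimple part.

Several tools are adapted from earlier work. The pseudodifferential extension of a crossed product is due to Connes \cite{Connes} and Baaj \cite{Baaj} for real Lie groups. Our $p$-adic version uses characters of congruence subgroups, as in the work of Howe \cite{Howe77} and Heifetz \cite{Heifetz}. The reduction to stabilizers follows the method of \cite{CEN}. The temperedness of tensor powers goes back to Cowling and Howe, and we use the form given by Oh \cite{Oh}.

The paper is arranged as follows. Section \ref{sneg} defines the obstruction groups and gives a criterion for their vanishing on an algebraic action. Section \ref{ssymb} constructs the symbol calculus and a natural map from the obstruction groups of an algebra to those of its crossed product. Section \ref{svan} contains the tensor power argument. We prove Theorem \ref{tmain} in Section \ref{ssimple} and the two corollaries in Section \ref{sadelic}.

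\section{The negligible coefficient algebras}\label{sneg}

We use the following conventions.

\begin{itemize}
\item Groups are second countable and locally compact. An \emph{$H$-algebra} is a separable $C^*$-algebra with a continuous action of $H$. The symbol $\otimes$ denotes the maximal tensor product of $C^*$-algebras.
\item $\lambda_B\colon B\rtimes H\to B\rtimes_rH$ is the map from the full to the reduced crossed product. Crossed products, with their ideals and quotients, are $H$-algebras for the inner action.
\item $e_U$ is the averaging projection of a compact subgroup $U$. A unitary representation is \emph{tempered} if it is weakly contained in the regular representation.
\item Algebraic groups are linear, defined over $\Qp$, and possibly disconnected, unless stated otherwise. For such a group $\mathbf H$ we write $H=\mathbf H(\Qp)$, and $\mathfrak h$ is its Lie algebra.
\end{itemize}

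\subsection{The obstruction groups}

We first recall the permanence properties of BCC. For (1) see \cite{HK}, for (2)--(4) see \cite{CE,CEO}, and for (5) see \cite{BMP}.

\begin{theorem}\label{tperm}
\begin{enumerate}
\item Groups with the Haagerup property, in particular amenable groups, satisfy BCC.
\item BCC passes to closed subgroups.
\item Let $V$ be a closed normal subgroup of $L$. If $L/V$ and the preimage in $L$ of every compact subgroup of $L/V$ satisfy BCC, then so does $L$.
\item BCC passes to finite direct products.
\item BCC passes to increasing unions of open subgroups.
\end{enumerate}
\end{theorem}

An $H$-algebra $A$ is \emph{weakly contractible} if it is $KK^K$-equivalent to $0$ for every compact subgroup $K\subset H$. This property is plainly preserved by pulling back along a group homomorphism and by tensoring with any $H$-algebra. The next result is due to Meyer and Nest \cite[\S\S4, 5, 10]{MN}.

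\begin{theorem}\label{tMN}
\begin{enumerate}
\item Induction from a closed subgroup preserves weak contractibility.
\item If $A$ is weakly contractible, then $K_*^{\mathrm{top}}(H;A)=0$. The group $H$ satisfies BCC if and only if $K_*(A\rtimes_rH)=0$ for all such $A$.
\item There is a weakly contractible $H$-algebra $A_H$ such that, for nuclear $B$, the map $\mu_{H,B}$ is bijective if and only if $K_*((A_H\otimes B)\rtimes_rH)=0$.
\end{enumerate}
\end{theorem}

We also need three facts on semisimple groups. They are found in \cite{KW}, \cite{Laf02,CEN} and \cite{KS}, respectively. For the first and third, note that $H$ has a closed cocompact amenable subgroup and acts properly on a Bruhat--Tits building.

\begin{theorem}\label{tss}
Let $\mathbf H$ be an algebraic group whose identity component is semisimple.
\begin{enumerate}
\item $H$ is exact, that is, reduced crossed products by $H$ preserve short exact sequences.
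\item $\mu_{H,\C}$ is bijective.
\item There is an idempotent $\gamma\in KK^H(\C,\C)$ with the following property. For every $B$, the reduced descent $j_r(\gamma_B)$ of $\gamma_B=\gamma\otimes1_B$ projects $K_*(B\rtimes_rH)$ onto the image of $\mu_{H,B}$.
\end{enumerate}
\end{theorem}

Let $H$ be exact. For a weakly contractible $H$-algebra $A$, put
\[
\cF(B)=\cF_A(B):=K_*\bigl((A\otimes B)\rtimes_rH\bigr).
\]
This functor of $B$ is invariant under equivariant homotopy and Morita equivalence, and it takes every equivariant extension to a six-term exact sequence. It therefore factors through $KK^H$ \cite{Meyer}.

\begin{definition}
An $H$-algebra $B$ is \textbf{negligible} if $\cF_A(B)=0$ for every weakly contractible $A$. An equivariant $*$-homomorphism $f$ is an \textbf{equivalence} if $\cF_A(f)$ is bijective for every such $A$.
\end{definition}

Thus $H$ satisfies BCC if and only if $\C$ is negligible. A surjection with negligible kernel is an equivalence, and so is the inclusion of an ideal with negligible quotient.

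\begin{lemma}\label{lneg}
\begin{enumerate}
\item If $B$ is negligible, so is $B\otimes B'$ for any $B'$. A tensor product of equivalences is an equivalence.
\item Let $Y$ be a compact $H$-space with $C(Y)$ negligible. If there is a unital equivariant $*$-homomorphism from $C(Y)$ to the center of $M(B)$, then $B$ is negligible.
\item Let $B_1,\dots,B_m$ be invariant ideals of an $H$-algebra. If $\bigcap_{j\in T}B_j$ is negligible for every non-empty $T\subset\{1,\dots,m\}$, then $\sum_jB_j$ is negligible.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), use $\cF_A(B\otimes B')=\cF_{A\otimes B'}(B)$. In (2), multiplication $C(Y)\otimes B\to B$ is a $*$-homomorphism that is left inverse to $b\mapsto1\otimes b$, so (1) applies. Part (3) follows by induction on $m$ from the six-term sequence, since the lattice of ideals is distributive.
\end{proof}

\begin{lemma}\label{lcpt}
Let $U$ be a compact normal subgroup of $L$. Then $L$ satisfies BCC if and only if $L/U$ does.
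\end{lemma}
\begin{proof}
One direction follows from Theorem \ref{tperm}(1) and (3). For the other, let $A$ be a weakly contractible $L/U$-algebra. It is weakly contractible for $L$, and $A\rtimes_r(L/U)$ is the direct summand of $A\rtimes_rL$ cut out by the central projection $e_U$. Apply Theorem \ref{tMN}(2).
\end{proof}

\subsection{The reduction to stabilizers}

\begin{proposition}\label{porbit}
Let an algebraic group $\mathbf Q$ act on a variety $\mathbf Y$ over $\Qp$. Let $J$ be an open subgroup of $Q$ and $U$ a compact normal subgroup of $J$. Put $H=J/U$ and $Y=\mathbf Y(\Qp)/U$.
\begin{enumerate}
\item The $H$-orbits in $Y$ are locally closed and their stabilizers are of type I.
\item If $H$ is exact and all these stabilizers satisfy BCC, then $C_0(Y)$ is negligible.
\end{enumerate}
\end{proposition}
\begin{proof}
The stabilizer of the image of $y\in\mathbf Y(\Qp)$ is a quotient of $J_y$, an open subgroup of $\mathbf Q_y(\Qp)$. The latter is of type I \cite{BE}, and this property passes to open subgroups and quotients.

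By Rosenlicht's theorem \cite{Ros}, a dense invariant open subvariety of $\mathbf Y$ has a geometric quotient over $\Qp$. By induction on the dimension and the six-term sequence, we may assume that $\mathbf Y$ itself has a geometric quotient $\mathbf T$. We get an $H$-invariant continuous map from $Y$ to the totally disconnected space $T=\mathbf T(\Qp)$. Each fiber of $\mathbf Y\to\mathbf T$ is a single geometric orbit, and orbit maps are submersions in characteristic zero. Hence the $H$-orbits are open in the fibers $Y_x$, $x\in T$. This proves (1).

For (2), $Y_x$ is a disjoint union of spaces $H/H_y$. Since $(A\otimes C_0(H/H_y))\rtimes_rH$ is Morita equivalent to $A\rtimes_rH_y$, we have $\cF(C_0(Y_x))=0$. For a compact open set $O\subset T$, let $Y_O$ be its preimage. By exactness and continuity of $K$-theory,
\[
\varinjlim_{O\ni x}\cF(C_0(Y_O))=\cF(C_0(Y_x))=0 .
\]
A class in $\cF(C_0(Y))$ comes from some $\cF(C_0(Y_O))$, and it vanishes over a neighborhood of each point of $O$. So it vanishes over each piece of a finite partition of $O$ into compact open sets, and it is zero.
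\end{proof}

\section{The symbol calculus on a $p$-adic Lie group}\label{ssymb}

Let $L$ be a Lie group over $\Qp$ of positive dimension. We write $\PP_L$ for the projective space of lines in $\mathfrak l^*$, with the coadjoint action. Functions on $\PP_L$ are viewed as functions on $\mathfrak l^*\setminus\{0\}$.

\subsection{The quantization of symbols}

\begin{proposition}\label{psymb}
There is a unital $L$-equivariant $*$-homomorphism
\[
\sigma\colon C(\PP_L)\longrightarrow M(C^*(L))/C^*(L)
\]
such that, for locally constant $a$, the element $\sigma(a)$ has a lift $\Op(a)$ with the following properties.
\begin{enumerate}
\item $\Op(a)$ commutes with an open subgroup of $L$.
\item $\Op(a)\in M(C^*(K))+C^*(L)$ for every compact open subgroup $K\subset L$.
\item Let $U\subset L$ be a compact subgroup with Lie algebra $\mathfrak u$. If $a$ vanishes on the lines in $\mathfrak u^\perp$, then $\Op(a)e_U\in C^*(L)$.
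\end{enumerate}
\end{proposition}
\begin{proof}
Choose a small lattice $\Lambda\subset\mathfrak l$ with $[\Lambda,\Lambda]\subset p^2\Lambda$. The sets $K_n=\exp(p^n\Lambda)$ form a basis of compact open subgroups, and $\exp$ induces group isomorphisms $p^n\Lambda/p^m\Lambda\cong K_n/K_m$ for $n\le m\le2n$ (see \cite[Chapter 9]{DDMS}). Let $\psi$ be a character of $\Qp$ with kernel $\mathbb Z_p$, and let $|\cdot|$ be the norm on $\mathfrak l^*$ whose unit ball is the dual lattice $\Lambda^*$. A distribution on $K_0$ is determined by its Fourier transform, the function on $\mathfrak l^*$ obtained by pairing it with $\exp X\mapsto\psi(-\xi(X))$.

Let $a$ be locally constant. Choose $r\ge1$ such that $a(\xi+\eta)=a(\xi)$ whenever $|\eta|\le p^{-r}|\xi|$. For $m\ge2r$, the characters of $K_{m-r}/K_m$ are indexed by $\xi\in p^{-m}\Lambda^*/p^{r-m}\Lambda^*$. Let $e_{m,\xi}\in C^*(K_{m-r})$ be the corresponding projections, and put
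\[
\Op_m(a)=\sum_{|\xi|=p^m}a(\xi)\,e_{m,\xi},\qquad \Op(a)=\sum_{m\ge2r}\Op_m(a).
\]
The Fourier transform of $\Op_m(a)$ is the restriction of $a$ to the sphere $|\xi|=p^m$, so $\Op_m(a)$ does not depend on $r$. Each $\Op_m$ is a $*$-homomorphism on the functions admitting the given $r$, and $\Op_m(1)=e_{K_m}-e_{K_{m-1}}$. These projections are mutually orthogonal and $(e_{K_m})$ is an approximate unit of $C^*(L)$. Hence the sum converges strictly and $\|\Op(a)\|\le\|a\|_\infty$. Modulo $C^*(L)$, the map $\Op$ is independent of $r$ and extends to a unital $*$-homomorphism $\sigma$.

The terms with $m\ge n+r$ lie in $C^*(K_n)$, which gives (2). For (1), elements sufficiently close to the identity normalize $K_0$ and act trivially on $\Lambda/p^r\Lambda$. They preserve the Fourier transform of $\Op(a)$.

To prove equivariance, let $g\in L$. Choose $n\ge r$ such that $\Ad(g)p^n\Lambda\subset\Lambda$ and $g\exp(X)g^{-1}=\exp(\Ad(g)X)$ on $p^n\Lambda$. The conjugate by $g$ of $\sum_{m\ge n+r}\Op_m(a)$ is a distribution on $K_0$. Its Fourier transform is locally constant and equals $g\cdot a$ outside a compact set. The same is true of $\Op(g\cdot a)$. Their difference is therefore a locally constant function on $K_0$, and it lies in $C^*(L)$.

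Finally, in (3), the group $U$ contains $\exp(\mathfrak u\cap p^{m-r}\Lambda)$ for large $m$. For such $m$, if $e_{m,\xi}e_U\ne0$, then $\psi\circ\xi$ is trivial on $\mathfrak u\cap p^{m-r}\Lambda$. This means that $\xi\in\mathfrak u^\perp+p^{r-m}\Lambda^*$. When $|\xi|=p^m$, it forces $a(\xi)=0$. So $\Op_m(a)e_U=0$ for all large $m$.
\end{proof}

\subsection{The passage to the crossed product}

Let $\mathbf H$ be an algebraic group whose identity component is semisimple and non-trivial. Let $\mathcal S\subset M(C^*(H))$ be the preimage of $\sigma(C(\PP_H))$. By Proposition \ref{psymb}(1), it is an $H$-algebra under conjugation. For an $H$-algebra $B$ with unitization $B^+$, define
\[
\Psi(B):=\overline{\operatorname{span}}\{bs: b\in B,\ s\in\mathcal S\}\subset M(B^+\rtimes H).
\]
It contains $B$ and $B\rtimes H$.

\begin{lemma}\label{lPsi}
$\Psi(B)$ is an $H$-algebra, functorial in $B$, and $B\rtimes H$ is an ideal in it. If $C(\PP_H)$ is negligible, the inclusion $B\rtimes H\to\Psi(B)$ is an equivalence.
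\end{lemma}
\begin{proof}
The elements of $B$ fixed by a compact open subgroup $K$ commute with $M(C^*(K))$, and as $K$ varies they are dense in $B$. By Proposition \ref{psymb}(2), we get $[b,s]\in B\rtimes H$ for all $b\in B$ and $s\in\mathcal S$. Since $B\rtimes H$ is an ideal of $M(B^+\rtimes H)$, it follows that $\Psi(B)$ is a $C^*$-algebra. It also follows that $C(\PP_H)$ acts unitally on $\Psi(B)/(B\rtimes H)$ by central multipliers, so Lemma \ref{lneg}(2) gives the last claim.

An equivariant homomorphism $f\colon B\to B'$ induces a nondegenerate map $B^+\rtimes H\to B'^+\rtimes H$. Its extension to multipliers sends $bs$ to $f(b)s$, which gives functoriality.
\end{proof}

Assume that $C(\PP_H)$ is negligible. The two inclusions $B\to\Psi(B)\leftarrow B\rtimes H$ then define a map
\begin{equation}\label{edelta}
\delta_B\colon\cF(B)\longrightarrow\cF(B\rtimes H),
\end{equation}
which is natural for equivariant $*$-homomorphisms.

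\begin{proposition}\label{pdelta}
\begin{enumerate}
\item Let $(\pi,\cH)$ be a unitary representation of $H$ and let $f\colon B\to\cK(\cH)$ be an equivariant $*$-homomorphism. Then $\cF(f)=\cF(f\rtimes\pi)\circ\delta_B$.
\item If $B\rtimes_rH$ is of type I and $\mu_{H,B}$ is bijective, then $\cF(\lambda_B)\circ\delta_B=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The representation $f^+\rtimes\pi$ of $B^+\rtimes H$ extends to multipliers and sends $bs$ to the compact operator $f(b)\pi(s)$. We obtain an equivariant map $\Psi(B)\to\cK(\cH)$ that restricts to $f$ on $B$ and to $f\rtimes\pi$ on $B\rtimes H$.

(2) The inner action on $B\rtimes_rH$ is exterior equivalent to the trivial action, naturally in $B$. Hence $\Phi(B):=\cF(B\rtimes_rH)$ is the composite of the descent $j_r\colon KK^H\to KK$ with a functor on $KK$. The transformation $\delta^r_B=\cF(\lambda_B)\circ\delta_B$ from $\cF$ to $\Phi$ is natural for $*$-homomorphisms. Every morphism in $KK^H$ is a composite of classes of $*$-homomorphisms and inverses of such classes \cite[\S6]{Meyer}. So $\delta^r$ is natural on $KK^H$, and
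\begin{equation}\label{egamma}
\Phi(\gamma_B)\circ\delta^r_B=\delta^r_B\circ\cF(\gamma_B).
\end{equation}

By Theorem \ref{tss}(3), $\cF_A(\gamma_B)$ projects onto the image of $\mu_{H,A\otimes B}$. This image is zero by Theorem \ref{tMN}(2), so the right side of \eqref{egamma} vanishes.

On the other hand, $1-j_r(\gamma_B)$ is an idempotent in $KK(B\rtimes_rH,B\rtimes_rH)$ that acts as zero on $K$-theory. A separable type I algebra satisfies the universal coefficient theorem, so the classes acting as zero form an ideal of square zero \cite{RS}. Thus $j_r(\gamma_B)=1$, and the left side of \eqref{egamma} is $\delta^r_B$.
\end{proof}

\section{The vanishing theorem via tensor powers}\label{svan}

In this section $\mathbf H$ is an algebraic group of dimension $d>0$ whose identity component is semisimple. We assume that $C(\PP_H)$ is negligible and that the following data are given.

\begin{itemize}
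\item[(H1)] A compact metrizable $H$-space $Y$ with $C(Y)$ negligible. For each $j\ge1$, the orbits in $Y^j$ are locally closed and have stabilizers of type I.
\item[(H2)] A unitary representation $(\pi_0,\cH_0)$ of $H$ on a separable infinite-dimensional space, with $\pi_0^{\otimes m_0}$ tempered for some $m_0\ge1$.
\item[(H3)] A $C^*$-algebra $\Psi_0\subset B(\cH_0)$ containing $1$ and $\cK(\cH_0)$, which is an $H$-algebra under $\Ad\pi_0$, with $\Psi_0/\cK(\cH_0)\cong C(Y)$ equivariantly.
\end{itemize}

\begin{theorem}\label{tvan}
If the unit map $\C\to\Psi_0$ is an equivalence, then $H$ satisfies BCC.
\end{theorem}

We prove this by comparing $\C$ with $\cK(\cH_0)$ through the type I algebra
\[
D:=\{f\in C([0,1],\Psi_0): f(0)\in\C1,\ f(1)\in\cK(\cH_0)\}.
\]
It contains the ideal $I=C_0((0,1],\cK(\cH_0))$, and $D/I=C_0(\cC)$. Here $\cC$ is the open cone obtained from $[0,1)\times Y$ by collapsing $\{0\}\times Y$ to a point. We use the following notation.

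\begin{itemize}
\item $m:=m_0+d$, and $\pi:=\pi_0^{\otimes m}$ acting on $\cH_m:=\cH_0^{\otimes m}$.
\item $q\colon D^{\otimes m}\to C_0(\cC^m)$ is the quotient map. Its kernel is $\sum_jI_j$, where $I_j$ is the ideal with $I$ in the $j$-th factor.
\item $\varrho\colon D^{\otimes m}\rtimes H\to C([0,1]^m,B(\cH_m))$ is the integrated form of the inclusion of $D^{\otimes m}$ and the representation $\pi$. Its image is $\cR$.
\item $\cR_j:=\varrho(I_j\rtimes H)$ and $\cR':=\cR/\sum_j\cR_j$. Thus $\cR'$ is a quotient of $C_0(\cC^m)\rtimes H$.
\end{itemize}

By (H1), the orbits in $\cC^j$ are locally closed and have type I stabilizers. Hence $C_0(\cC^j)\rtimes H$ is of type I, and each of its irreducible representations is induced from the stabilizer of a point (see \cite[Chapter 8]{Williams}).

\begin{lemma}\label{lR}
The quotient map $\cR\to\cR'$ is an equivalence.
\end{lemma}
\begin{proof}
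Let $T\subset\{1,\dots,m\}$ be non-empty. An intersection of ideals is their product, so
\[
\bigcap_{j\in T}\cR_j=\varrho\Bigl(\bigl(\textstyle\bigcap_{j\in T}I_j\bigr)\rtimes H\Bigr).
\]
Fix $i\in T$. The ideal $\bigcap_{j\in T}I_j$ has a tensor factor $C_0((0,1])$ in the $i$-th variable, and $\pi$ does not depend on that variable. So the algebra above is the tensor product of $C_0((0,1])$ with an $H$-algebra, and it is equivariantly contractible. Apply Lemma \ref{lneg}(3).
\end{proof}

The next lemma is the only place where (H2) is used. Temperedness of $\pi$ alone would not suffice, since the stabilizers in $\cC^m$ need not be amenable.

\begin{lemma}\label{lreduced}
The map $C_0(\cC^m)\rtimes H\to\cR'$ factors through $C_0(\cC^m)\rtimes_rH$.
\end{lemma}
\begin{proof}
Let $\theta$ be an irreducible representation of $\cR'$. We must show that it factors through the reduced crossed product. We have $\theta=\Ind_{H_c}^H(\ev_c,\tau)$ for a point $c=(c_1,\dots,c_m)\in\cC^m$ and a unitary representation $\tau$ of its stabilizer $H_c$. It is enough to show that $\tau$ is tempered.

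The Lie algebra of $H_c$ is the intersection of those of the groups $H_{c_i}$. At most $d$ of them are needed to form this intersection. So there is a set $T$ with $|T|\le d$ such that $H_c$ is open in the stabilizer $H_{c'}$ of $c'=(c_i)_{i\in T}$.

The algebra $\cR$ acts faithfully and nondegenerately on $L^2([0,1]^m)\otimes\cH_m$. Consider the map $D^{\otimes T}\rtimes H\to M(\cR)$. On this Hilbert space it is the tensor product of a covariant representation with a multiple of $\pi_0^{\otimes(m-|T|)}$. The latter is tempered because $m-|T|\ge m_0$. By Fell absorption, the map factors through $D^{\otimes T}\rtimes_rH$.

Let $\theta'$ be its composite with the extension of $\theta$ to $M(\cR)$. It annihilates the kernel of $D^{\otimes T}\to C_0(\cC^T)$. As $H$ is exact, $\theta'$ factors through $C_0(\cC^T)\rtimes_rH$. Induction in stages gives
\[
\theta'=\Ind_{H_{c'}}^H(\ev_{c'},\tau'),\qquad\tau'=\Ind_{H_c}^{H_{c'}}\tau .
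\]
The orbit $O$ of $c'$ is locally closed. By exactness again, $\theta'$ factors through $C_0(\overline O)\rtimes_rH$. It then restricts to the ideal $C_0(O)\rtimes_rH$, which is Morita equivalent to $C_r^*(H_{c'})$. Hence $\tau'$ is tempered. Since $H_c$ is open in $H_{c'}$, the representation $\tau$ is contained in $\tau'|_{H_c}$ and is tempered too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tvan}]
Evaluation at $1$ maps $D$ onto $\cK(\cH_0)$. Its kernel is the mapping cone of $\C\to\Psi_0$, which is negligible by hypothesis. By Lemma \ref{lneg}(1), evaluation at $(1,\dots,1)$ is an equivalence
\[
f\colon D^{\otimes m}\longrightarrow\cK(\cH_m).
\]
Since $\cF(\cK(\cH_m))\cong\cF(\C)$, it suffices to prove that $\cF(f)=0$.

Put $B=C_0(\cC^m)$. Evaluation at the vertex $C_0(\cC)\to\C$ has the negligible kernel $C_0((0,1))\otimes C(Y)$. So its $m$-th tensor power $B\to\C$ is an equivalence. By Theorems \ref{tMN}(3) and \ref{tss}(2), the map $\mu_{H,B}$ is bijective. Proposition \ref{pdelta}(2) and the naturality of \eqref{edelta} now give
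\[
\cF\bigl(\lambda_B\circ(q\rtimes H)\bigr)\circ\delta_{D^{\otimes m}}=\cF(\lambda_B)\circ\delta_B\circ\cF(q)=0 .
\]
By Lemma \ref{lreduced}, the composite of $\varrho$ with $\cR\to\cR'$ factors through $\lambda_B\circ(q\rtimes H)$. Lemma \ref{lR} therefore yields
\[
\cF(\varrho)\circ\delta_{D^{\otimes m}}=0 .
\]
Finally, $f\rtimes\pi$ is $\varrho$ followed by evaluation at $(1,\dots,1)$. Proposition \ref{pdelta}(1) gives $\cF(f)=0$.
\end{proof}

\section{The equivalence theorem for simple groups}\label{ssimple}

Let $G$ and $\Gamma$ be as in Theorem \ref{tmain}. If $G$ satisfies BCC, then so does $\Gamma$. A group of rank one acts properly on a tree and so has the Haagerup property. We therefore assume that $G$ has rank at least two and that $\Gamma$ satisfies BCC. By restriction of scalars, we write $G=\mathbf G(\Qp)$. We use two facts about $X=G/\Gamma$.

\begin{itemize}
\item $X$ is compact \cite{Tamagawa}. Hence each compact open subgroup has a finite-dimensional space of fixed vectors in $L^2(X)$, and $C^*(G)$ acts on $L^2(X)$ by compact operators.
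\item The complement $L^2_0(X)$ of the constants has no $G^+$-fixed vectors, as $G^+\Gamma=G$. By \cite{Oh}, its matrix coefficients on a dense subspace lie in $L^s(G)$ for some $s<\infty$. Hence $L^2_0(X)^{\otimes m_0}$ is tempered for some $m_0$.
\end{itemize}

\subsection{The standard subgroups}

\begin{definition}
Let $\mathbf N\subset\mathbf G$ be a connected semisimple subgroup with normalizer $\mathbf Q$. A \textbf{standard subgroup} attached to $\mathbf N$ is an open subgroup $J\subset Q$ that contains $N$, with $J/N$ compact. Its \textbf{size} is $\dim\mathbf N$.
\end{definition}

The group $G$ is standard, and the standard subgroups of size $0$ are compact. We shall prove by induction on the size that every standard subgroup satisfies BCC. So fix $d>0$ and assume this for all sizes less than $d$.

\begin{example}
Let $G=\SL_4(\Qp)$ and identify $\mathfrak g^*$ with $\mathfrak g$. The line spanned by $\operatorname{diag}(1,1,1,-3)$ has stabilizer $\GL_3(\Qp)$. This group has a subgroup $\SL_3(\Qp)$ with property (T), and it need not meet $\Gamma$ in a lattice. The induction is needed to treat such stabilizers.
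\end{example}

\begin{lemma}\label{lsmall}
Let $\mathbf S\subset\mathbf G$ be an algebraic subgroup with $\dim\mathbf S<d$. Let $L\subset G$ be a closed subgroup that normalizes $\mathbf S$ and contains $S$, with $L/S$ compact. Then $L$ satisfies BCC.
\end{lemma}
\begin{proof}
Write the normalizer of $\mathbf S$ as $\mathbf R\ltimes\mathbf V$, where $\mathbf V$ is its unipotent radical and $\mathbf R\subset\mathbf G$ has reductive identity component \cite{Mostow}. Let $\phi$ be the projection to $\mathbf R$. The group $\mathbf S'=\phi(\mathbf S)$ is normal in $\mathbf R$, so its identity component is reductive. Let $\mathbf N'$ be the derived group of that component. It is semisimple, normal in $\mathbf R$, and of dimension less than $d$.

Put $L'=\phi(L)S'$. This is a closed subgroup of $R$, being the product of a compact set and $S'$. The group $L'/S'$ is compact and $S'/N'$ is virtually abelian, so $L'/N'$ is amenable. In a totally disconnected group every compact subgroup lies in a compact open one. Hence the preimage in $L'$ of a compact subgroup of $L'/N'$ is a closed subgroup of a standard subgroup attached to $\mathbf N'$. By the induction hypothesis and Theorem \ref{tperm}, $L'$ satisfies BCC.

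As $V$ is amenable, Theorem \ref{tperm}(3) shows that $L'\ltimes V$ satisfies BCC. It contains $L$ as a closed subgroup.
\end{proof}

From now on, $J$ is a standard subgroup of size $d$ attached to $\mathbf N$, and $\mathbf Z$ is the centralizer of $\mathbf N$ in $\mathbf G$.

\begin{lemma}\label{lH}
There is a torsion-free compact open subgroup $U\subset Z$ that is contained and normal in $J$. The quotient $H=J/U$ is the group of rational points of an algebraic group with identity component $\mathbf N$.
\end{lemma}
\begin{proof}
All derivations of $\mathfrak n$ are inner, so $\mathfrak q=\mathfrak n\oplus\mathfrak z$. Thus $Z\to Q/N$ is open with finite kernel, and $J\cap Z$ is compact and open in $Z$. It has a torsion-free open subgroup. This subgroup has only finitely many $J$-conjugates, because $J$ acts through the compact group $J/N$. Let $U$ be their intersection.

The finite group $N\cap U$ is trivial, and $NU$ is open of finite index in $J$. So $N$ is an open normal subgroup of finite index in $H$. Coset representatives $h_i$ act on $\mathbf N$ by automorphisms defined over $\Qp$, and they multiply up to elements of $N$. The same formulas make $\bigsqcup_i\mathbf Nh_i$ an algebraic group, whose rational points form $H$.
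\end{proof}

By Lemma \ref{lcpt}, it is enough to prove BCC for $H$. Below, negligibility refers to $H$.

\begin{lemma}\label{lY}
Let $W\neq0$ be an algebraic representation of $\mathbf Q$ over $\Qp$ with no non-zero $\mathbf N$-fixed vectors. Then the $H$-space $\PP(W)/U$ satisfies {\rm(H1)}, and so does each of its closed invariant subsets. In particular, $C(\PP_H)$ is negligible.
\end{lemma}
\begin{proof}
Let $y\in\PP(W)$ and $\mathbf S=\mathbf N_y$. The connected semisimple group $\mathbf N$ has no non-trivial characters, so it fixes no line in $W$. Thus $\dim\mathbf S<d$.

The stabilizer of $Uy$ in $J$ is $L=J_yU$. It normalizes $\mathbf S$, since $U$ centralizes $\mathbf N$. The map $\mathbf Q_y/\mathbf S\to\mathbf Q/\mathbf N$ is a closed immersion. So $Q_y/S$ is a closed subgroup of $(\mathbf Q/\mathbf N)(\Qp)$, and $J_y/S$ is its intersection with the compact group $J/N$. Hence $L/S$ is compact. By Lemmas \ref{lsmall} and \ref{lcpt}, the stabilizer $L/U\subset H$ satisfies BCC. Proposition \ref{porbit}(2) shows that $C(\PP(W)/U)$ is negligible.

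For the $j$-th power, apply Proposition \ref{porbit}(1) to $\PP(W)^j$ and the subgroup of $\mathbf Q^j$ of tuples whose entries are congruent modulo $\mathbf Z$. As open subgroup take the tuples in $J^j$ whose entries are congruent modulo $U$. Its quotient by $U^j$ is $H$.

Closed invariant subsets inherit (H1) by Lemma \ref{lneg}(2). The last claim is the case $W=\mathfrak n^*$, on which $U$ acts trivially.
\end{proof}

\subsection{The symbols on the quotient by the lattice}

The hypothesis on $\Gamma$ enters through the following lemma.

\begin{lemma}\label{lX}
The $H$-algebra $C(U\backslash X)$ is negligible.
\end{lemma}
\begin{proof}
Let $A$ be a weakly contractible $H$-algebra, viewed also as a $J$-algebra. The stabilizers of $U$ on $X$ are finite, hence trivial. So $e_U$ is a full projection in the multiplier algebra of $C(X)\rtimes U$, and therefore in that of $(A\otimes C(X))\rtimes_rJ$. The corresponding corner is $(A\otimes C(U\backslash X))\rtimes_rH$. Applying Green's imprimitivity theorem twice, we obtain Morita equivalences
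\[
(A\otimes C(X))\rtimes_rJ\ \sim\ \bigl(\Ind_J^GA\otimes C(G/\Gamma)\bigr)\rtimes_rG\ \sim\ (\Ind_J^GA)\rtimes_r\Gamma .
\]
The $\Gamma$-algebra $\Ind_J^GA$ is weakly contractible by Theorem \ref{tMN}(1). So the last algebra has trivial $K$-theory.
\end{proof}

Let
\[
\cH:=L^2(X)^U=\C\oplus\cH_0,\qquad\cH_0:=L^2_0(X)^U .
\]
The group $H$ acts on these spaces. They are infinite-dimensional, as $\mathfrak z\ne\mathfrak g$. The representation $\cH_0^{\otimes m_0}$ of $J$ is contained in the restriction of a tempered representation of $G$, and the compact normal subgroup $U$ acts trivially on it. So it is tempered for $H$, and (H2) holds.

Let $W=\mathfrak z^\perp\subset\mathfrak g^*$. Since $\mathfrak z$ is the space of $\mathbf N$-fixed vectors in $\mathfrak g$, complete reducibility shows that $W$ has no non-zero $\mathbf N$-fixed vectors.

\begin{proposition}\label{pcalkin}
There is a unital $H$-equivariant $*$-homomorphism
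\[
\sigma_X\colon C(\PP(W)/U)\longrightarrow B(\cH)/\cK(\cH)
\]
whose image commutes with that of $C(U\backslash X)$. The action of $H$ on the preimage $\Psi\subset B(\cH)$ of its image is norm continuous.
\end{proposition}
\begin{proof}
Apply Proposition \ref{psymb} to $G$ and let the operators act on $L^2(X)$, where $C^*(G)$ acts compactly. Let $a$ be a locally constant $U$-invariant function on $\PP_G$. Then $\Op(a)$ commutes with an open subgroup $U'\subset U$, and it commutes with each element of $U$ modulo compact operators. Since $e_U$ is a finite average of translates of $e_{U'}$, the commutator $[\Op(a),e_U]$ is compact. Hence $a\mapsto e_U\Op(a)e_U$ extends to a unital $J$-equivariant $*$-homomorphism
\[
C(\PP_G)^U\longrightarrow B(\cH)/\cK(\cH).
\]
The Lie algebra of $U$ is $\mathfrak z$. By Proposition \ref{psymb}(3), this map kills the functions vanishing on $\PP(W)$. It therefore induces $\sigma_X$.

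A locally constant function on the compact space $X$ is fixed by a compact open subgroup of $G$. By Proposition \ref{psymb}(2), it commutes with $\Op(a)$ modulo compact operators. If it is $U$-invariant, it also commutes with $e_U$. Continuity of the action follows from Proposition \ref{psymb}(1).
\end{proof}

The image of $\sigma_X$ is $C(Y)$ for a closed invariant subset $Y\subset\PP(W)/U$, and $Y$ satisfies (H1) by Lemma \ref{lY}. Let $e\in\cK(\cH)$ be the projection onto the constants, and put
\[
\Psi_0:=(1-e)\Psi(1-e)\subset B(\cH_0).
\]
Then $\Psi_0/\cK(\cH_0)\cong C(Y)$, so (H3) holds.

\begin{proposition}\label{punit}
The unit map $u_0\colon\C\to\Psi_0$ is an equivalence.
\end{proposition}
\begin{proof}
Let $\Psi_X\subset B(\cH)$ be the $H$-algebra generated by $\Psi$ and $C(U\backslash X)$. By Proposition \ref{pcalkin}, the quotient $\Psi_X/\cK(\cH)$ is commutative and contains $C(Y)$ unitally. It is negligible by Lemma \ref{lneg}(2). Hence the inclusions
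\[
\cK(\cH)\to\Psi_X\qquad\text{and}\qquad\cK(\cH_0)\to\Psi_0
\]
are equivalences. The corner inclusions of $\C e$ and $\cK(\cH_0)$ in $\cK(\cH)$ are equivalences by Morita invariance. It follows that both the inclusion $i\colon\Psi_0\to\Psi_X$ and the map $v\colon\C\to\Psi_X$ with $v(1)=e$ are equivalences.

The unit map $u\colon\C\to\Psi_X$ is the sum of the orthogonal homomorphisms $v$ and $i\circ u_0$. It also factors through $C(U\backslash X)$. By Lemma \ref{lX},
\[
0=\cF(u)=\cF(v)+\cF(i)\circ\cF(u_0).
\]
Thus $\cF(u_0)=-\cF(i)^{-1}\circ\cF(v)$ is bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmain}]
By Lemma \ref{lY}, $C(\PP_H)$ is negligible, and we have verified (H1)--(H3). By Proposition \ref{punit} and Theorem \ref{tvan}, the group $H$ satisfies BCC, and so does $J$. This completes the induction on the size. Taking $\mathbf N=\mathbf G$ and $J=G$ proves the theorem.
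\end{proof}

\begin{example}
Mumford's lattice \cite{Mumford} is a torsion-free group acting simply transitively on the vertices of the building of $G=\PGL_3(\mathbb Q_2)$. Here $G/G^+\cong\mathbb Z/3$ permutes the vertex types cyclically, so $G^+\Gamma=G$. Hence BCC for this one finitely presented group is equivalent to BCC for all closed subgroups of $\PGL_3(\mathbb Q_2)$.
\end{example}

\section{The equivalence theorem for semisimple and adelic groups}\label{sadelic}

We use the following elementary observation. Let $\Gamma$ be a lattice in $G_1\times G_2$ and let $K\subset G_2$ be a compact open subgroup. Then $\Gamma\cap(G_1\times K)$ is a lattice in the open subgroup $G_1\times K$. It projects with finite kernel onto a lattice in $G_1$. If $\Gamma$ satisfies BCC, so does this lattice, by Theorem \ref{tperm}(2) and Lemma \ref{lcpt}.

\begin{proof}[Proof of Corollary \ref{csemisimple}]
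Theorem \ref{tperm}(2) gives $(2)\Rightarrow(3)$. Lattices exist by Borel and Harder \cite{BH}, so $(3)\Rightarrow(1)$.

Assume (1) and write $G$ as a product of simply connected almost simple factors. By the observation above, each factor has a lattice satisfying BCC. The anisotropic factors are compact, and Theorem \ref{tmain} applies to the others. Theorem \ref{tperm}(4) gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cadelic}]
The group $\mathbf G(F)$ is a lattice in $\mathbf G(\mathbb A)$. Since the archimedean factors are compact, it is also a lattice in $\mathbf G(\mathbb A_f)$. If it satisfies BCC, the observation above gives a lattice in each $\mathbf G(F_v)$ that satisfies BCC. Corollary \ref{csemisimple} then proves $(1)\Rightarrow(2)$.

The group $\mathbf G(\mathbb A)$ is an increasing union of open subgroups, each the product of a compact group with finitely many $\mathbf G(F_v)$. So $(2)\Rightarrow(3)$ follows from Theorem \ref{tperm}(4) and (5). Finally, $(3)\Rightarrow(1)$ is Theorem \ref{tperm}(2).
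\end{proof}

\begin{remark}
The proof uses that the field is $p$-adic in two ways. The compact open subgroup $U$ of the centralizer removes the $\mathbf N$-fixed directions from the symbol space. Characteristic zero is used for the Levi decomposition, the openness of orbits and the compactness of $X$. We make no claim for other local fields.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Baaj} S. Baaj, Calcul pseudo-diff\'erentiel et produits crois\'es de $C^*$-alg\`ebres I, II, \emph{C. R. Acad. Sci. Paris} 307 (1988).

\bibitem{BCH} P. Baum, A. Connes and N. Higson, Classifying space for proper actions and $K$-theory of group $C^*$-algebras, \emph{Contemp. Math.} 167 (1994).

\bibitem{BMP} P. Baum, S. Millington and R. Plymen, Local-global principle for the Baum--Connes conjecture with coefficients, \emph{$K$-Theory} 28 (2003).

\bibitem{BE} B. Bekka and S. Echterhoff, On unitary representations of algebraic groups over local fields, \emph{Represent. Theory} 25 (2021).

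\bibitem{BH} A. Borel and G. Harder, Existence of discrete cocompact subgroups of reductive groups over local fields, \emph{J. Reine Angew. Math.} 298 (1978).

\bibitem{CE} J. Chabert and S. Echterhoff, Permanence properties of the Baum--Connes conjecture, \emph{Doc. Math.} 6 (2001).

\bibitem{CEN} J. Chabert, S. Echterhoff and R. Nest, The Connes--Kasparov conjecture for almost connected groups and for linear $p$-adic groups, \emph{Publ. Math. IH\'ES} 97 (2003).

\bibitem{CEO} J. Chabert, S. Echterhoff and H. Oyono-Oyono, Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 14 (2004).

\bibitem{Connes} A. Connes, $C^*$-alg\`ebres et g\'eom\'etrie diff\'erentielle, \emph{C. R. Acad. Sci. Paris} 290 (1980).

\bibitem{Decay} \emph{Decay rate and the Baum--Connes conjecture for high rank cocompact lattices}, preprint, arXiv:2612.24252.

\bibitem{DDMS} J. Dixon, M. du Sautoy, A. Mann and D. Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

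\bibitem{Heifetz} D. Heifetz, $p$-adic oscillatory integrals and wave front sets, \emph{Pacific J. Math.} 116 (1985).

\bibitem{HK} N. Higson and G. Kasparov, $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space, \emph{Invent. Math.} 144 (2001).

\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, Counterexamples to the Baum--Connes conjecture, \emph{Geom. Funct. Anal.} 12 (2002).

\bibitem{Howe77} R. Howe, Kirillov theory for compact $p$-adic groups, \emph{Pacific J. Math.} 73 (1977).

\bibitem{KS} G. Kasparov and G. Skandalis, Groups acting on buildings, operator $K$-theory, and Novikov's conjecture, \emph{$K$-Theory} 4 (1991).

\bibitem{KW} E. Kirchberg and S. Wassermann, Permanence properties of $C^*$-exact groups, \emph{Doc. Math.} 4 (1999).

\bibitem{Laf02} V. Lafforgue, $K$-th\'eorie bivariante pour les alg\`ebres de Banach et conjecture de Baum--Connes, \emph{Invent. Math.} 149 (2002).

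\bibitem{Laf08} V. Lafforgue, Un renforcement de la propri\'et\'e (T), \emph{Duke Math. J.} 143 (2008).

\bibitem{Laf12} V. Lafforgue, La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques, \emph{J. Noncommut. Geom.} 6 (2012).

\bibitem{Meyer} R. Meyer, Equivariant Kasparov theory and generalized homomorphisms, \emph{$K$-Theory} 21 (2000).

\bibitem{MN} R. Meyer and R. Nest, The Baum--Connes conjecture via localisation of categories, \emph{Topology} 45 (2006).

\bibitem{Mostow} G. D. Mostow, Fully reducible subgroups of algebraic groups, \emph{Amer. J. Math.} 78 (1956).

\bibitem{Mumford} D. Mumford, An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$, \emph{Amer. J. Math.} 101 (1979).

\bibitem{Oh} H. Oh, Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants, \emph{Duke Math. J.} 113 (2002).

\bibitem{OpenAI} OpenAI, \emph{An irrational-trace counterexample to reduced Baum--Connes}, and \emph{A torsion-free counterexample to reduced Baum--Connes injectivity}, preprints, 2026, github.com/openai/math.

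\bibitem{Oyono} H. Oyono-Oyono, Baum--Connes conjecture and group actions on trees, \emph{$K$-Theory} 24 (2001).

\bibitem{RS} J. Rosenberg and C. Schochet, The K\"unneth theorem and the universal coefficient theorem for Kasparov's generalized $K$-functor, \emph{Duke Math. J.} 55 (1987).

\bibitem{Ros} M. Rosenlicht, A remark on quotient spaces, \emph{An. Acad. Brasil. Ci.} 35 (1963).

\bibitem{Tamagawa} T. Tamagawa, On discrete subgroups of $p$-adic algebraic groups, in \emph{Arithmetical Algebraic Geometry}, Harper \& Row, 1965.

\bibitem{Valette} A. Valette, \emph{The Baum--Connes conjecture: a concise course}, preprint, arXiv:2610.01802.

\bibitem{Williams} D. Williams, \emph{Crossed products of $C^*$-algebras}, Math. Surveys Monogr. 134, Amer. Math. Soc., 2007.

\end{thebibliography}

\end{document}
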